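\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\p{{\mathbb P}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\z{{\mathbb Z}}
\def\ee{\mathrm{e}}
\def\qed{\hfill$\Box$\bigskip}

\begin{document}

\centerline{\Large\bf The extinction rate of critical branching random walk}
\medskip
\centerline{\Large\bf in random environment on $\z^d$}
\bigskip\bigskip

{\leftskip=2truecm \rightskip=2truecm \small
\noindent{\slshape\bfseries Summary.} We consider a critical branching random walk on $\z^d$, $d\ge3$, whose offspring laws are i.i.d.\ in space and time, and determine how fast it dies out in the whole weak disorder phase. Kolmogorov's $1/n$ law holds exactly in the $L^2$ region. At the boundary of this region the survival probability is of order $1/(n\log n)$. Beyond it, the order is $n^{-1/(\kappa-1)}$, where $\kappa$ is the tail exponent of the associated directed polymer. At the critical disorder strength the exponent is $d/2$, with an unbounded correction. The same exponents govern the survival probability of the slightly supercritical process.
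\par}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

A critical Galton--Watson process with finite variance is alive at time $n$ with probability of order $1/n$. When the offspring law is resampled at each generation, the critical order becomes $n^{-1/2}$ (Kozlov~\cite{kozlov}). Branching random walks in an environment that varies in both space and time were introduced by Birkner, Geiger and Kersting~\cite{bgk}. Comets and Yoshida~\cite{cy11} found the threshold for survival, and Garet and Marchand~\cite{gm} proved extinction at the threshold. As far as we know, the rate of this extinction has remained open. We determine it for $d\ge 3$ whenever the disorder is weak.

Let $(\omega_{n,x},q_{n,x})$, $(n,x)\in\z\times\z^d$, be i.i.d.\ pairs under $\P$. Here $\omega_{n,x}$ is a bounded non-constant real random variable, and $q_{n,x}$ is a probability on $\{0,1,2,\dots\}$. For $\beta>0$, put $\eta_{n,x}:=\ee^{\beta\omega_{n,x}}/\E(\ee^{\beta\omega_{n,x}})$. We assume that for some $\lambda\in[1,2]$ and $\varepsilon_0>0$, almost surely,
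\begin{equation}\label{H}
\sum_k k\,q_{n,x}(k)=\lambda\eta_{n,x},\qquad \sum_{k\ge2}q_{n,x}(k)\ge\varepsilon_0,\qquad \sum_k k^3q_{n,x}(k)\le \frac1{\varepsilon_0}.
\end{equation}
Poisson laws with means $\lambda\eta_{n,x}$ are an example.

We start with one particle at the origin at time $0$. A particle at $x$ at time $n$ is replaced by $k$ children with probability $q_{n,x}(k)$. Each child then jumps, independently, to a uniformly chosen neighbour of $x$. Let $Z_n$ be the number of particles at time $n$. We write $P_q$ for the law of the process given the environment, $\p$ for the averaged law, and
$$
m_n:=\p(Z_n>0),\qquad \theta:=\lim_{n\to\infty}m_n .
$$

The mean of $Z_n$ given the environment is the partition function of a directed polymer. Let $(S_n)$ be simple random walk, $p_n(x):=P(S_n=x)$, and
$$
V_n(x):=E\Big[\prod_{k=1}^n\eta_{k,S_k}\,{\bf 1}_{\{S_n=x\}}\Big],\qquad M_n:=\sum_xV_n(x).
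$$
Then $W_n:=\lambda^{-n}E_q(Z_n)=\eta_{0,0}M_{n-1}$ for $n\geq 1$. Both $(M_n)$ and $(W_n)$ are martingales, with limits $M_\infty$ and $W_\infty$. Define
$$
\kappa=\kappa(\beta):=\sup\big\{p\ge1:\ \sup\nolimits_n\E(M_n^p)<\infty\big\}.
$$
We use the following facts. Part (i) is due to Comets and Yoshida~\cite{cy06} and Junk and Lacoin~\cite{jl1}, part (ii) to Junk~\cite{j1} and Junk and Lacoin~\cite{jl1,jl2}, and part (iii) to Junk~\cite{j2}.

\bigskip

\noindent{\bf Theorem A} {\it Let $d\ge3$.

{\rm (i)} There is $\beta_c\in(0,\infty]$ such that $M_\infty>0$ a.s.\ if $\beta\le\beta_c$ (weak disorder), whereas $\lim_n\frac1n\E(\log M_n)<0$ if $\beta>\beta_c$.

{\rm (ii)} If $\beta\le\beta_c$, then $1+\frac2d\le\kappa<\infty$, and there are $c,c'>0$ such that for $A\ge1$,
\begin{equation}\label{tail}
cA^{-\kappa}\le\P\Big(\sup_{n,x}V_n(x)\ge A\Big)\le\P\Big(\sup_nM_n\ge A\Big)\le c'A^{-\kappa}.
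\end{equation}
Moreover, $\kappa(\beta_c)=1+\frac2d$.

{\rm (iii)} If $1+\frac2d<p<\min\{\kappa,2\}$, there are $r,c>0$ such that $\E[V_n(x)^p]\le c\,p_n(x)^p$ whenever $|x|\le rn$.}

\bigskip

Let $\pi$ be the probability that two independent copies of $(S_n)$ meet at some time $n\ge1$. Define $\beta_2$ by $\pi\E(\eta^2)=1$, with $\beta_2:=\infty$ if there is no solution. Statements about $\beta=\beta_2$ or $\beta=\beta_c$ are void when the value is infinite. Our first result locates $\kappa$.

\begin{theorem}\label{t:kappa}
We have $\kappa>2$ for $\beta<\beta_2$, $\kappa(\beta_2)=2$, and $\kappa>1+\frac2d$ for $\beta<\beta_c$. The function $\kappa$ is strictly decreasing on $[\beta_2,\beta_c]$.
\end{theorem}

We now state the main result. We write $a_n\asymp b_n$ if $a_n/b_n$ is bounded away from $0$ and $\infty$, and $a_n\approx b_n$ if $\log a_n/\log b_n\to1$. Let
$$
\nu:=\frac1{\min\{\kappa,2\}-1}\in\Big[1,\frac d2\Big].
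$$

\begin{theorem}\label{t:main}
Let $d\ge3$ and $\lambda=1$.

{\rm (i)} If $\beta<\beta_2$, then $n\,m_n\to1/b$, where
$$
b:=\frac12\,\E\Big[\sum_kk(k-1)q_{0,0}(k)\Big]\,\frac{1-\pi}{1-\pi\E(\eta^2)} .
$$
Under $\p(\,\cdot\,|\,Z_n>0)$, $Z_n/n$ converges in law to an exponential variable of mean $b$.

{\rm (ii)} If $\beta=\beta_2$, then $m_n\asymp1/(n\log n)$.

{\rm (iii)} If $\beta_2<\beta<\beta_c$, then $m_n\asymp n^{-1/(\kappa-1)}$.

{\rm (iv)} If $\beta=\beta_c$, then $m_n\approx n^{-d/2}$, but $n^{d/2}m_n\to\infty$.

{\rm (v)} If $\beta\le\beta_c$, then $P_q(Z_n>0)\approx n^{-\nu}$, $\P$-a.s. If $\beta<\beta_c$, then
$$
\frac{P_q(Z_n>0)}{m_n}\;\longrightarrow\;W_\infty\qquad\hbox{in }L^1(\P).
$$
\end{theorem}

\begin{theorem}\label{t:near}
Let $d\ge3$ and $\lambda=1+\varepsilon$, with $\beta$, $\varepsilon_0$ and the law of $\omega$ fixed. As $\varepsilon\downarrow0$,
$$
\theta\asymp
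\begin{cases}
\varepsilon &\hbox{if }\beta<\beta_2,\\
\varepsilon/\log(1/\varepsilon)&\hbox{if }\beta=\beta_2,\\
\varepsilon^{1/(\kappa-1)}&\hbox{if }\beta_2<\beta<\beta_c,
\end{cases}
$$
and $\theta\approx\varepsilon^{d/2}$ if $\beta=\beta_c$.
\end{theorem}

\noindent{\bf Remark.} (i) Since $\kappa(\beta_2)=2>\kappa(\beta_c)$, the interval $(\beta_2,\beta_c)$ is non-empty when $\beta_2<\infty$. On it, the exponents depend on the disorder strength, although the offspring numbers have uniformly bounded third moments.

(ii) The survival probabilities solve a lattice version of the logistic equation with multiplicative noise, see (\ref{rec}). For that equation in dimension $d>2$, Grinstein, Mu\~noz and Tu~\cite{gmt} predicted a weak-noise regime with mean-field exponents and a strong-noise regime. In our model the mean-field exponents are correct for $\beta\le\beta_2$, and fail on the rest of the weak disorder phase.

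(iii) If $\beta>\beta_c$ and $\lambda=1$, then $m_n\le\E(W_n\wedge1)$ decays exponentially, by Theorem A(i) and Azuma's inequality for $\log W_n$. The survival threshold is then larger than $\lambda=1$, and we prove nothing about it. We also identify neither the constants in Theorem \ref{t:main}(ii)--(iii) nor the correction in (iv).

\bigskip

The method comes from Hu and Shi~\cite{hs}, who studied a concave recursion attached to a random walk on a tree. They compared its normalized solution with Mandelbrot's cascade. The tail exponent $\kappa$ of the cascade then gives the second moment of the solution as a power of its mean, which closes a scalar recursion for the mean. Rousselin~\cite{rousselin} later sharpened these estimates on trees. Here the polymer takes the place of the cascade.

The comparison in \cite{hs} rests on the independence of disjoint subtrees, which has no counterpart on $\z^d$. We replace it by three arguments. We restart the recursion from constant data. We dominate its martingale increments by those of the polymer. Finally, we show that large values of the polymer survive the nonlinearity and do not cluster; this is the main step, and it can be carried out only for $\beta<\beta_c$.

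Section \ref{s:kappa} proves Theorem \ref{t:kappa}. Section \ref{s:ineq} sets up the recursion and gathers some inequalities. In Section \ref{s:main} we deduce Theorems \ref{t:main} and \ref{t:near} from Proposition \ref{p:key}, whose proof occupies Section \ref{s:key}.

The letters $c$, $c_1$, $c_2,\dots$ denote positive finite constants, and $c$ may change from line to line. Unless otherwise stated, they depend only on $d$, $\beta$, $\varepsilon_0$, the law of $\omega$ and any exponent that has been fixed. We fix $B$ such that $1/B\le\eta\le B$.

\section{Proof of Theorem \ref{t:kappa}}\label{s:kappa}

Junk~\cite{j2} used hypercontractivity to prove that $\kappa>1+\frac2d$ for $\beta<\beta_c$ when $\omega$ has finite support. To treat all bounded $\omega$, we combine this idea with a strict form of the convex comparison in \cite[Lemma 3.1]{hs}. The tensorization step is classical, see Krakowiak and Szulga~\cite{ks}.

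\begin{lemma}\label{l:hyper}
Let $0<\beta<\beta'$ and $p_0\in(1,2)$. There is $\delta>0$ such that $\|M_n^\beta\|_{p+\delta}\le\|M_n^{\beta'}\|_p$ for all $n$ and all $p\in[p_0,2]$.
\end{lemma}

\noindent{\it Proof.} Let $\eta$ and $\eta'$ be the weights at $\beta$ and $\beta'$, viewed as functions of $\omega$. Both have mean one, and $\eta'/\eta$ is strictly increasing. Hence $\eta'-\eta$ has the sign of $\omega-\omega_*$ for some $\omega_*$. For a strictly convex $C^1$ function $\chi$,
$$
\chi(\eta')-\chi(\eta)\ge\chi'(\eta)(\eta'-\eta)\ge\chi'(\eta(\omega_*))(\eta'-\eta),
$$
and the first inequality is strict when $\eta'\ne\eta$. Thus $\E\chi(\eta)<\E\chi(\eta')$.

Put $\xi:=\eta-1$ and $\xi':=\eta'-1$. We claim that for small $\delta$,
\begin{equation}\label{two}
\|x+y\xi\|_{p+\delta}\le\|x+y\xi'\|_p,\qquad x,y\in\mathbb R,\quad p\in[p_0,2].
\end{equation}
Uniformly in $p\in[p_0,3]$, we have $\|1+y\xi\|_p=1+\frac{p-1}2y^2\E(\xi^2)+O(|y|^3)$, and similarly for $\xi'$. Since $\E(\xi^2)<\E(\xi'^2)$, (\ref{two}) holds for small $\delta$ when $x^2+y^2=1$ and $|y|\le y_0$, for some $y_0>0$. On the compact set where $x^2+y^2=1$, $|y|\ge y_0$ and $p\in[p_0,2]$, the inequality is strict for $\delta=0$. It therefore persists for small $\delta$, and (\ref{two}) follows by homogeneity.

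Now $M_n$ is an affine function of each of finitely many independent weights. Apply (\ref{two}) to one weight, conditionally on the others. By Minkowski's integral inequality, the resulting inner $L^p$ norm can be moved outside the $L^{p+\delta}$ norm over the other weights. Induction on the number of weights completes the proof.\qed

The next lemma shows that large values are reached quickly. It uses the supermultiplicativity argument of \cite{j1,jl2}.

\begin{lemma}\label{l:fast}
Let $\beta\le\beta_c$ and $\delta>0$. There is $c(\delta)$ such that for all small $s>0$ and all $n\ge c(\delta)\log(1/s)$,
$$
\E[(sW_n-1)^+]\ge s^{\kappa+\delta}.
$$
\end{lemma}

\noindent{\it Proof.} By (\ref{tail}), there are $A>1$ and $T$ such that $\P(\max_{j\le T,\,x}V_j(x)\ge A)\ge A^{-\kappa-\delta/2}$. Restart from a point where this level is first reached. After $r$ such steps, the strong Markov property gives
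$$
\P\Big(\max_{j\le rT}M_j\ge A^r\Big)\ge A^{-r(\kappa+\delta/2)} .
$$
Take the least $r$ with $A^r\ge2/s$. For $n>rT$, Jensen's inequality and optional stopping yield
$$
\E[(sW_n-1)^+]\ge\E[(sM_{n-1}-1)^+]\ge\P\Big(\max_{j\le rT}M_j\ge\frac2s\Big)\ge c(A)\,s^{\kappa+\delta/2}.
$$
This is at least $s^{\kappa+\delta}$ for small $s$.\qed

\noindent{\it Proof of Theorem \ref{t:kappa}.} Lemma \ref{l:hyper} shows that
\begin{equation}\label{strict}
\kappa(\beta)>\min\{\kappa(\beta'),2\},\qquad \beta<\beta'\le\beta_c.
\end{equation}
With Theorem A(ii), this gives $\kappa>1+\frac2d$ for $\beta<\beta_c$.

We have $\E(M_n^2)=E[(\E\eta^2)^{N_n}]$, where $N_n$ counts the meetings of two walks at times $1,\dots,n$, and $P(N_\infty\ge j)=\pi^j$. For $\beta<\beta_2$, therefore,
\begin{equation}\label{M2}
\E(M_n^2)\uparrow\frac{1-\pi}{1-\pi\E(\eta^2)}<\infty .
\end{equation}
Hence $\beta_2\le\beta_c$, and $\kappa>2$ on $(0,\beta_2)$ by (\ref{strict}).

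At $\beta_2$, $\E(M_n^2)$ is unbounded and at most $n+1$. The first property gives $\kappa(\beta_2)\le2$. If $\kappa(\beta_2)<2$, Lemma \ref{l:fast} and the bound $x^2\ge(x-1)^+$ would force exponential growth of $\E(W_n^2)$. So $\kappa(\beta_2)=2$. Finally, (\ref{strict}) gives $\kappa<2$ on $(\beta_2,\beta_c]$, and then strict monotonicity.\qed

\section{Some elementary inequalities}\label{s:ineq}

From now on, $\beta\le\beta_c$. For $t\in[0,1]$, let
$$
f_{n,x}(t):=1-\sum_kq_{n,x}(k)(1-t)^k,\qquad \ell_{n,x}(t):=\lambda\eta_{n,x}t-f_{n,x}(t).
$$
Each $f_{n,x}$ is increasing and concave, with $f_{n,x}(0)=0$ and $f'_{n,x}(0)=\lambda\eta_{n,x}$. By (\ref{H}),
\begin{equation}\label{ell}
\frac{\varepsilon_0}2\,t^2\le\ell_{n,x}(t)\le\frac{t^2}{\varepsilon_0},\qquad
\ell_{n,x}(t)=\frac{t^2}2\sum_kk(k-1)q_{n,x}(k)+O(t^3).
\end{equation}
We set $f_{n,x}(t):=f_{n,x}(1)$ for $t>1$. This preserves concavity and the bound $\ell_{n,x}(t)\le ct^2$.

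Let $Qg(x)$ be the average of $g$ over the neighbours of $x$. For $g:\z^d\to[0,\infty)$, define $u_0^g=v_0^g:=g$ and
\begin{equation}\label{rec}
u_{n+1}^g(x):=f_{n+1,x}\big(Qu_n^g(x)\big),\qquad v_{n+1}^g(x):=\eta_{n+1,x}\,Qv_n^g(x).
\end{equation}
We identify $s\in[0,1]$ with the constant function. Reversing time in the environment shows that
\begin{equation}\label{law}
\big(u_n^s(0),\,v_n^1(0)\big)\ \overset{law}{=}\ \big(1-E_q[(1-s)^{Z_n}],\,W_n\big),
\end{equation}
jointly in $s$. In particular, $m_n=\Psi_n(1)$, where
$$
\Psi_n(s):=\E[u_n^s(0)].
$$

For $k\le n$, let $G((k,y),(n,x))$ be the value at $(n,x)$ of the linear recursion started from ${\bf 1}_{\{y\}}$ at time $k$. Thus $V_n(x)=G((0,0),(n,x))$. Looking backward from a point $(n,0)$, put
$$
X_j(y):=G((n-j,y),(n,0)),\qquad \overline W_j:=\sum_yX_j(y).
$$
Then $(\overline W_j)$ is a martingale with the law of $(W_j)$, and $\overline W_n=v_n^1(0)$. The process $(X_{j+1})_{j\ge0}$ has the law of $(\eta_{0,0}QV_j)_{j\ge0}$.

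\begin{lemma}\label{l:basic}
{\rm (i)} The map $g\mapsto u_n^g(x)$ is increasing and concave, and $|u_n^g-u_n^h|\le\lambda^nv_n^{|g-h|}$. In particular, $u_n^g\le\lambda^nv_n^g$.

{\rm (ii)} $\Psi_{n+j}(s)\le\Psi_n(\Psi_j(s))$.

{\rm (iii)} $\lambda\Psi_n(s)-\Psi_{n+1}(s)=\E[\ell_{n+1,0}(Qu_n^s(0))]\asymp\E[u_n^s(0)^2]$, uniformly in $n$ and $s$.

{\rm (iv)} If $\lambda=1$, then
$$
v_n^g(x)-u_n^g(x)=\sum_{k=1}^n\sum_yG((k,y),(n,x))\,\ell_{k,y}\big(Qu_{k-1}^g(y)\big).
$$
\end{lemma}

\noindent{\it Proof.} Parts (i) and (iv) follow by induction on $n$. The field $u_j^s$ has constant mean $\Psi_j(s)$ and is independent of the later maps, so (ii) follows from (i) and Jensen's inequality. Part (iii) follows from (\ref{ell}) and translation invariance.\qed

Define an increasing function on $(0,1]$ by
$$
\varphi(s):=
\begin{cases}
s&\hbox{if }\kappa>2,\\
s\log(\ee/s)&\hbox{if }\kappa=2,\\
s^{\kappa-1}&\hbox{if }\kappa<2.
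\end{cases}
$$
With $\alpha:=\min\{\kappa-1,\frac12\}$, it satisfies
\begin{equation}\label{phi}
\varphi(ts)\le c\,t^\alpha\varphi(s),\qquad s,t\in(0,1].
\end{equation}
Let $M^*:=\sup_jM_j$ and $\tau(A):=\inf\{j:M_j\ge A\}$.

\begin{lemma}\label{l:poly}
{\rm (i)} For $s\in(0,1]$, $\E[(sM^*\wedge1)^2]\le c\,s\varphi(s)$.

{\rm (ii)} For $A\ge2$, $\E\big[\sum_{j<\tau(A)}\sum_xV_j(x)^2\big]\le c\,A\varphi(1/A)$.

{\rm (iii)} If $1+\frac2d<p<\min\{\kappa,2\}$, then $a_j:=\sum_x\E[V_j(x)^p]\le c\,j^{-d(p-1)/2}$ for $j\ge1$. In particular, $a:=\sum_{j\ge0}a_j<\infty$.

The same bounds, and the upper bound in $(\ref{tail})$, hold for $(X,\overline W)$ in place of $(V,M)$.
\end{lemma}

\noindent{\it Proof.} Part (i) follows by integrating (\ref{tail}).

The conditional variance of $M_{j+1}-M_j$ is ${\rm Var}(\eta)\sum_x(QV_j(x))^2\ge c\sum_xV_j(x)^2$. Also $M_{j+1}\le BM_j$, so $M_{j\wedge\tau(A)}\le M^*\wedge BA$. Hence the left side of (ii) is at most $c\,\E[(M^*\wedge BA)^2]$, and (i) applies.

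In (iii), the sum over $|x|\le rj$ is bounded by Theorem A(iii) and $\max_xp_j(x)\le cj^{-d/2}$. The variable $\sum_{|x|>rj}V_j(x)$ has exponentially small mean and is bounded in $L^{p'}$ for some $p'>p$. By interpolation, its $p$-th moment is exponentially small.

For $(X,\overline W)$, use the identity in law above. For (ii), note that the conditional variance of $\overline W_{j+1}-\overline W_j$ equals ${\rm Var}(\eta)\sum_yX_j(y)^2$.\qed

\section{Proof of Theorems \ref{t:main} and \ref{t:near}}\label{s:main}

The following proposition says that, started from the constant $s$, the recursion loses a fraction of order $\varphi(s)$ of its mean at each step, and stays close to a multiple of the linear solution.

\begin{proposition}\label{p:key}
{\rm (i)} There is $c_1$ such that, whenever $\lambda^ns\le1$,
$$
\Psi_n(s)\ge\lambda^ns\Big(1-c_1\sum_{k<n}\varphi(\lambda^ks)\Big).
$$

{\rm (ii)} Let $\beta<\beta_c$ and $n(s):=\lfloor1/(2c_1\varphi(s))\rfloor$. There are $s_0,c_2\in(0,1)$ such that
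$$
\Psi_{n(s)}(s)\le(\lambda^{n(s)}-c_2)\,s,\qquad 0<s\le s_0 .
$$

{\rm (iii)} If $\lambda=1$, then $\sup_n\E\big|u_n^s(0)-\Psi_n(s)v_n^1(0)\big|=o(s)$ as $s\to0$.

{\rm (iv)} If $\lambda=1$, then for each $L>0$, $\sum_x\E[u_n^{Lp_n}(x)]\to L$ as $n\to\infty$.
\end{proposition}

We admit the proposition until Section \ref{s:key}.

\bigskip

\noindent{\it Proof of Theorem \ref{t:main}.} Here $\lambda=1$.

\medskip

\noindent{\it Orders of magnitude.} For large $n$, choose $s$ with $\varphi(s)=1/(2c_1n)$. Proposition \ref{p:key}(i) gives $m_n\ge\Psi_n(s)\ge s/2$. Hence
\begin{equation}\label{lower}
\varphi(m_n)\ge c/n .
\end{equation}

By Lemma \ref{l:basic}(iii), $m_{n+1}\le m_n-cm_n^2$, so $m_n\to0$. Let $\beta<\beta_c$, and choose $t_0$ with $m_{t_0}\le s_0$. Put $s_j:=(1-c_2)^js_0$ and $t_{j+1}:=t_j+n(s_j)$. By Lemma \ref{l:basic}(ii) and Proposition \ref{p:key}(ii), $m_{t_j}\le s_j$ for all $j$. By (\ref{phi}), $t_{j+1}\le c/\varphi(s_j)$. For $t_j\le n<t_{j+1}$ we thus get $\varphi(m_n)\le\varphi(s_j)\le c/n$. Therefore
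\begin{equation}\label{order}
\varphi(m_n)\asymp1/n,\qquad\beta<\beta_c .
\end{equation}
In view of Theorem \ref{t:kappa}, this proves (ii) and (iii).

\medskip

\noindent{\it Proof of (iv).} Since $u_n^s\le\min\{\lambda^nsv_n^1,1\}$, Lemma \ref{l:fast} gives, for any $\lambda\geq 1$ and all small $s$,
\begin{equation}\label{crude}
\Psi_n(s)\le\lambda^ns-s^{\kappa+\delta},\qquad n\ge c(\delta)\log(1/s).
\end{equation}
By (\ref{lower}), $\log(1/m_j)\le c\log N$ for $j\le N$. So for a fixed large $j_0$ and some $n$ of order $\log N$, the sequence $x_r:=m_{j_0+rn}$ satisfies $x_{r+1}\le x_r-x_r^{\kappa+\delta}$ as long as $j_0+rn\le N$. This yields $m_N\le c(\delta)(N/\log N)^{-1/(\kappa+\delta-1)}$. Since $\kappa=1+\frac2d$, we obtain $m_n\approx n^{-d/2}$.

Next, fix $L>0$. For large $n$ we have $Lp_n\le1$, so $\E[u_n^{Lp_n}(x)]\le m_n$. Also $\E[u_n^{Lp_n}(x)]\le Lp_{2n}(x)$, and the sum of these bounds over $|x|>3\sqrt n$ is at most $2L/9$. By Proposition \ref{p:key}(iv),
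$$
c\,n^{d/2}m_n\ge\tfrac79L-o(1),
$$
with $c$ depending only on $d$. As $L$ is arbitrary, $n^{d/2}m_n\to\infty$.

\medskip

\noindent{\it Proof of (v).} We now know that $m_n\approx n^{-\nu}$. Markov's inequality and the Borel--Cantelli lemma along $n=2^j$, together with monotonicity in $n$, give the almost sure upper bound. For the lower bound, take $s:=n^{-\nu-\delta}$. The variable
$$
W_n-s^{-1}\big(1-E_q[(1-s)^{Z_n}]\big)
$$
is non-negative. By Proposition \ref{p:key}(i), its mean is at most $c_1n\varphi(s)$, which is bounded by a negative power of $n$. So it tends to $0$ a.s.\ along $n=2^j$. There $P_q(Z_n>0)\ge s(W_\infty-o(1))$, and we conclude by monotonicity.

Now let $\beta<\beta_c$. Fix an even integer $L\ge4$, and put $i:=\lfloor n/L\rfloor$ and $s:=m_i$. By Lemma \ref{l:basic}(i), the sequence
$$
\Delta_j:=\E[u_j^1(0)-u_j^s(0)]=m_j-\Psi_j(s)
$$
is non-negative and non-increasing. By Lemma \ref{l:basic}(ii), $\Delta_j\le m_j-m_{j+i}$. Summing over $j=\lceil n/2\rceil+ri$, $0\le r<L/2$, and using (\ref{order}), we get
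\begin{equation}\label{entrance}
m_n-\Psi_n(s)\le\frac2L\,m_{\lceil n/2\rceil}\le\frac cL\,m_n,\qquad s\le c(L)\,m_n .
\end{equation}
With Proposition \ref{p:key}(iii), this gives
$$
\E\big|u_n^1(0)-m_nv_n^1(0)\big|\le2\big(m_n-\Psi_n(s)\big)+o(s)\le\Big(\frac{2c}L+o(1)\Big)m_n .
$$
Let $n\to\infty$ and then $L\to\infty$. Since $W_n\to W_\infty$ in $L^1$, (v) follows from (\ref{law}).

\medskip

\noindent{\it Proof of (i).} Fix $p\in(2,\min\{\kappa,3\})$. The variables $Qv_k^1(0)$ have the law of $M_k$, so they are bounded in $L^p$, and they dominate $Qu_k^s(0)/s$. By Proposition \ref{p:key}(iii) and interpolation,
$$
\|Qu_k^s(0)-\Psi_k(s)\,Qv_k^1(0)\|_2=o(s),\qquad \E[(Qu_k^s(0))^3]=o(s^2),
$$
uniformly in $k$. Lemma \ref{l:basic}(iii), (\ref{ell}) and (\ref{M2}) then give
$$
\Psi_k(s)-\Psi_{k+1}(s)=b_k\Psi_k(s)^2+o(s^2),
$$
uniformly in $k$, for a sequence $b_k\to b$ that does not depend on $s$. With $s=t/n$, the sequence $n\Psi_k(t/n)$ is thus an Euler scheme of step $1/n$ for $y'=-by^2$, $y(0)=t$. Hence
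\begin{equation}\label{ode}
n\Psi_n(t/n)\to\frac t{1+bt},\qquad t>0 .
\end{equation}
Letting $t\to\infty$ gives $\liminf nm_n\ge1/b$. In (\ref{entrance}) we have $s\le t/n$ for some $t=t(L)$, so $(1-c/L)\limsup nm_n\le1/b$ for large $L$. Thus $nm_n\to1/b$. Finally,
$$
\mathbb E\big[(1-t/n)^{Z_n}\,\big|\,Z_n>0\big]=1-\frac{\Psi_n(t/n)}{m_n}\to\frac1{1+bt},
$$
which is the Laplace transform of the exponential law of mean $b$.\qed

\noindent{\it Proof of Theorem \ref{t:near}.} Apply Proposition \ref{p:key}(i) with initial value $\lambda^{-n}s$. By (\ref{phi}),
$$
m_n\ge s\Big(1-c_1\sum_{j\ge1}\varphi(\lambda^{-j}s)\Big)\ge s\Big(1-\frac{c\,\varphi(s)}\varepsilon\Big)
$$
for every $n$. Choosing $\varphi(s)=\varepsilon/(2c)$ shows that $\varphi(\theta)\ge c\varepsilon$.

By Lemma \ref{l:basic}(iii), $m_{n+1}\le\lambda m_n-cm_n^2$, so $\theta\le c\varepsilon$. By Lemma \ref{l:basic}(ii) and the continuity of $\Psi_n$, $\theta\le\Psi_n(\theta)$ for all $n$.

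If $\beta<\beta_c$ and $\varepsilon$ is small, Proposition \ref{p:key}(ii) gives $\lambda^{n(\theta)}\ge1+c_2$. Thus $\varphi(\theta)\le c\varepsilon$, and so $\varphi(\theta)\asymp\varepsilon$.

If $\beta=\beta_c$, we have shown that $\theta\ge c\varepsilon^{d/2}$. We may therefore use (\ref{crude}) with $s=\theta$ and $n$ of order $\log(1/\varepsilon)$. It gives $\theta^{\kappa+\delta-1}\le\lambda^n-1\le c(\delta)\,\varepsilon\log(1/\varepsilon)$, which completes the proof.\qed

\section{Proof of Proposition \ref{p:key}}\label{s:key}

The maps $f_{n,x}/\lambda$ are increasing and concave, have slope $\eta_{n,x}$ at $0$, and satisfy the two-sided bound in (\ref{ell}). These are the only properties of the maps used in this section. So everything proved here for $\lambda=1$ also applies to them, with the same constants.

\subsection{Proof of (i)}

By Lemmas \ref{l:basic} and \ref{l:poly}(i),
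\begin{equation}\label{step}
\lambda\Psi_k(s)-\Psi_{k+1}(s)\le c\,\E[(\lambda^ksW_k\wedge1)^2]\le c_1\lambda^ks\,\varphi(\lambda^ks).
\end{equation}
Multiply by $\lambda^{n-1-k}$ and sum over $k<n$.\qed

\subsection{Proof of (ii)}

Put $T:=\lceil s^{-(\min\{\kappa,2\}-1)/2}\rceil$, so that $T=o(n(s))$. It suffices to prove that for small $s$,
\begin{equation}\label{second}
\E[u_k^s(0)^2]\ge c\,s\varphi(s),\qquad T\le k\le n(s).
\end{equation}
Indeed, summing Lemma \ref{l:basic}(iii) then gives $\Psi_{n(s)}(s)\le\lambda^{n(s)}s-c\,(n(s)-T)\,s\varphi(s)$.

Replacing $f$ by $f/\lambda$ decreases $u$, so we may assume $\lambda=1$. By (i),
\begin{equation}\label{half}
\Psi_k(s)\ge s/2,\qquad k\le n(s).
\end{equation}
This proves (\ref{second}) when $\kappa>2$. In the remaining case, (\ref{second}) follows from the next lemma: directly if $\kappa<2$, and by integrating $2t\,\P(u_k^s(0)\ge t)$ over $[s^{1/2},s^{1/4}]$ if $\kappa=2$.

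\begin{lemma}\label{l:peak}
Let $\lambda=1$ and $1+\frac2d<\kappa\le2$. There are $t_*,c>0$ such that for small $s$ and $T\le k\le n(s)$,
$$
\P\big(u_k^s(0)\ge t\big)\ge c\,(s/t)^\kappa ,
$$
for $t=t_*$ if $\kappa<2$, and for all $t\in[s^{1/2},s^{1/4}]$ if $\kappa=2$.
\end{lemma}

\noindent{\it Proof.} Choose $p\in(1+\frac2d,\kappa)$ so close to $\kappa$ that, with $\gamma:=\frac d2(p-1)-1>0$,
\begin{equation}\label{choice}
\kappa-p<\gamma(\kappa-1)/2 .
\end{equation}
Put $\sigma:=s/4$ and $A:=2t/\sigma$. We take $t_*\le1/8$, so that $2\le A\le1/s$ for small $s$.

For a space-time point $z=(i,y)$, let $w^z$ solve the nonlinear recursion started from $\sigma{\bf 1}_{\{y\}}$ at time $i$. Let $z'$ be a later point. We call the pair $(z,z')$ {\it large} if $G(z,z')\ge A$. We call it {\it good} if it is large, $w^z(z')\ge t$, and the times of $z$ and $z'$ differ by at most $T$.

\medskip

\noindent{\it Step 1: there are many good pairs.} Take $z=(0,0)$ and write $w=w^z$. By (\ref{tail}), the expected number of points $z'$ with $(z,z')$ large is at least $c_3A^{-\kappa}$. Let $K\ge1$ and $\tau:=\tau(KA)$. A large pair that is not good is of one of three kinds, according to the time $j$ of $z'=(j,x)$.

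First, suppose $j>T$. By Lemma \ref{l:poly}(iii), the expected number of such pairs is at most $cA^{-p}T^{-\gamma}$. This is $o(A^{-\kappa})$ as $s\to0$, by (\ref{choice}).

Second, suppose $j\ge\tau$. Let ${\cal F}_i$ be generated by the environment up to time $i$. Since $V_j(x)=\sum_yV_i(y)G((i,y),(j,x))$, Jensen's inequality gives
\begin{equation}\label{green}
\E\Big[\sum_{j\ge i}\sum_xV_j(x)^p\,\Big|\,{\cal F}_i\Big]\le a\,M_i^p .
\end{equation}
On $\{\tau<\infty\}$ we have $M_\tau\le BKA$. So the expected number of pairs of this kind is at most
$$
A^{-p}a(BKA)^p\,\P(\tau<\infty)\le c\,K^{p-\kappa}A^{-\kappa}.
$$
We fix $K$ so that this is at most $c_3A^{-\kappa}/8$.

Third, suppose $j<\tau$ and $w_j(x)<t$. Then $R_j(x):=\sigma V_j(x)-w_j(x)\ge\sigma A/2$. The indicator of such a pair is therefore at most
$$
\Big(\frac{V_j(x)}A\Big)^{p-1}\frac{2R_j(x)}{\sigma A}\,{\bf 1}_{\{j<\tau\}} .
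$$
We have $Qw_{i-1}(y)\le\sigma QV_{i-1}(y)\le\sigma BV_i(y)$. By Lemma \ref{l:basic}(iv) and (\ref{ell}),
$$
R_j(x)\le c\,\sigma^2\sum_{i\le j}\sum_yV_i(y)^2\,G((i,y),(j,x)).
$$
By H\"older's inequality and (\ref{green}),
$$
\E\Big[\sum_{j\ge i}\sum_xG((i,y),(j,x))\,V_j(x)^{p-1}\,\Big|\,{\cal F}_i\Big]\le a^{1/p}(aM_i^p)^{1-1/p}=a\,M_i^{p-1},
$$
and $M_i\le KA$ for $i<\tau$. By Lemma \ref{l:poly}(ii), the expected number of pairs of the third kind is at most
$$
c\,\sigma A^{-p}(KA)^{p-1}\,\E\Big[\sum_{i<\tau}\sum_yV_i(y)^2\Big]\le c\,K^p\,\frac tA\,\varphi(1/A).
$$
If $\kappa<2$, this equals $cK^pt_*A^{-\kappa}$, and we fix $t_*$ to make it at most $c_3A^{-\kappa}/8$. If $\kappa=2$, it is at most $cK^ps^{1/4}\log(\ee/s)A^{-2}=o(A^{-2})$.

Altogether, for small $s$, the expected number of $z'$ such that $(z,z')$ is good is at least $c_3A^{-\kappa}/2$.

\medskip

\noindent{\it Step 2: good pairs make $u$ large.} Let $o:=(k,0)$. Let $N$ be the number of points $z=(i,y)$ such that $(z,o)$ is good and $u_i^s(y)\ge\sigma$; note that $i\ge k-T\ge0$. If $N\ge1$, monotonicity gives $u_k^s(0)\ge w^z(o)\ge t$.

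By (\ref{half}), the bound $u_i^s\le sv_i^1$ and H\"older's inequality,
$$
\frac s2\le\frac s4+s\,\|W_i\|_p\,\P\big(u_i^s(y)\ge\sigma\big)^{1-1/p}.
$$
So $\P(u_i^s(y)\ge\sigma)\ge c_4$. This event is in ${\cal F}_i$, whereas the goodness of $(z,o)$ depends only on the environment after time $i$. By translation invariance and Step 1,
\begin{equation}\label{EN}
\E(N)\ge c_3c_4A^{-\kappa}/2 .
\end{equation}

\noindent{\it Step 3: large pairs do not cluster.} Look backward from $o$. We have $N\le N^*:=\#\{(j,y):X_j(y)\ge A\}$. Let $\tau':=\inf\{j:\overline W_j\ge A\}$. Only times $j\ge\tau'$ contribute to $N^*$.

On $\{\tau'<\infty\}$ we have $\overline W_{\tau'}\le BA$ and $X_{\tau'+j}=\sum_yX_{\tau'}(y)X_j^{(y)}$. Here $X^{(y)}$ is the backward process from $(k-\tau',y)$. It is a translated copy of $X$, independent of the layers revealed up to $\tau'$. By Jensen's inequality,
$$
N^*\le A^{-p}\sum_{j\ge\tau'}\sum_xX_j(x)^p\le B^p\sum_y\frac{X_{\tau'}(y)}{\overline W_{\tau'}}\,Y_y,\qquad Y_y:=\sum_{j\ge0}\sum_xX_j^{(y)}(x)^p .
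$$
Each $Y_y$ has the law of $Y:=\sum_{j,x}X_j(x)^p$, which is integrable by Lemma \ref{l:poly}(iii). Using Jensen's inequality again, for any $L>0$,
$$
\E[N^*{\bf 1}_{\{N^*>L\}}]\le2\,\E[(N^*-L/2)^+]\le c\,A^{-\kappa}\,\E[(B^pY-L/2)^+].
$$
Fix $L$, independent of $s$, $t$ and $k$, so that the right side is at most $c_3c_4A^{-\kappa}/4$. Then (\ref{EN}) gives $\P(N\ge1)\ge c_3c_4A^{-\kappa}/(4L)$. Since $A=8t/s$, the lemma follows.\qed

\subsection{Proof of (iii)}

Look backward from $(n,0)$, and let ${\cal G}_r$ be generated by the environment at times $n-r+1,\dots,n$. Fix $r$. For $n\le r$, (\ref{step}) gives $\E|u_n^s(0)-\Psi_n(s)\overline W_n|\le2c_1rs\varphi(s)$. So assume $n>r$.

Starting from ${\cal G}_r$, reveal the relevant sites $(n-j,y)$, $r\le j<n$, one at a time, in order of increasing $j$. Resampling the environment at $(n-j,y)$ changes $u_{n-j}^s$ only at $y$, and by at most $B\,Qu_{n-j-1}^s(y)$. By Lemma \ref{l:basic}(i), it changes $u_n^s(0)$ by at most $B\,X_j(y)\,Qu_{n-j-1}^s(y)$.

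Here $X_j(y)$ has already been revealed. The factor $Qu_{n-j-1}^s(y)$ is independent of the revealed sites and has mean at most $s$. So the corresponding increment of the Doob martingale of $u_n^s(0)$ is at most $BsX_j(y)$ in absolute value. Davis' inequality~\cite{davis} gives
$$
\E\big|u_n^s(0)-\E[u_n^s(0)\,|\,{\cal G}_r]\big|\le c\,s\,\delta_r,\qquad \delta_r:=\E\Big[\Big(\sum_{j\ge r}\sum_yX_j(y)^2\Big)^{1/2}\Big].
$$
Stop $\overline W$ at level $A$ and use Lemma \ref{l:poly}(i)--(ii). This shows that
$$
\P\Big(\sum_{j,y}X_j(y)^2>A^2\Big)\le c\,\frac{\varphi(1/A)}A\le c\,A^{-1-\alpha}.
$$
Hence $\delta_0<\infty$, and $\delta_r\to0$ by dominated convergence.

By Lemma \ref{l:basic}(i), $\E[u_n^s(0)\,|\,{\cal G}_r]\le\Psi_{n-r}(s)\overline W_r$. The means of the two sides differ by $\Psi_{n-r}(s)-\Psi_n(s)\le c_1rs\varphi(s)$. Consequently,
$$
\frac1s\,\E\big|u_n^s(0)-\Psi_n(s)\overline W_n\big|\le c\,\delta_r+2c_1r\varphi(s)+\sup_{j\ge r}\E|W_j-W_r| .
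$$
Let $s\to0$ and then $r\to\infty$.\qed

\subsection{Proof of (iv)}

For $g$ with finite support, let $D_n(g):=\sum_x(g(x)-\E[u_n^g(x)])\ge0$. This is a convex function of $g$.

Run the nonlinear recursion from time $n$ to time $2n$, starting from $LV_n$, and call the solution $(w_j)_{n\le j\le2n}$. The initial value has mean $Lp_n$ and is independent of the later maps. By Jensen's inequality,
$$
D_n(Lp_n)\le\E[D_n(LV_n)]=\E\Big[\sum_{j=n}^{2n-1}\sum_y\ell_{j+1,y}(Qw_j(y))\Big].
$$
Let $K\ge2$ and $\tau:=\tau(K)$. Since $w_j\le LV_j$, the terms with $j<\tau$ contribute at most
$$
c\,L^2\,\E\Big[\sum_{n\le j<\tau}\sum_yV_j(y)^2\Big].
$$
This tends to $0$ as $n\to\infty$, by Lemma \ref{l:poly}(ii).

The process $\sum_yw_j(y)$ is a non-negative supermartingale, and the conditional means of the terms above form its compensator. So the terms with $j\ge\tau$ contribute at most
$$
L\,\E[M_{\tau\vee n}{\bf 1}_{\{\tau<\infty\}}]=L\,\E[M_\infty{\bf 1}_{\{\tau<\infty\}}],
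$$
where we used the uniform integrability of $(M_n)$. This tends to $0$ as $K\to\infty$. Hence $D_n(Lp_n)\to0$, which is (iv).\qed

\end{document}
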